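\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\on}{\operatorname}
\newcommand{\Bun}{\on{Bun}}
\newcommand{\Op}{\on{Op}}
\newcommand{\Ext}{\on{Ext}}
\newcommand{\End}{\on{End}}
\newcommand{\Gr}{\on{Gr}}
\newcommand{\ad}{\on{ad}}
\newcommand{\tr}{\on{tr}}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathcal D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\g}{\mathfrak g}
\newcommand{\bb}{\mathfrak b}
\newcommand{\n}{\mathfrak n}
\newcommand{\la}{\lambda}
\newcommand{\ol}{\overline}
\newcommand{\LG}{{}^L\!G}

\begin{document}

\title[The Petersson norm formula]{The Petersson norm formula in the analytic Langlands correspondence}
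\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a simply connected simple group and $X$ a complex curve of genus $g>1$. The analytic Langlands correspondence assigns an eigenfunction on $\Bun_G$ to each $\LG$-oper with real monodromy. We compute its $L^2$ norm. In a normalization that is read off at a single generic point of $\Bun_G$, the squared norm is the determinant of the Goldman pairing between the tangent space to the opers and its complex conjugate, up to a constant independent of the oper. This is the analogue for complex curves of the expression of a Petersson norm as an adjoint $L$-value. The result is unconditional and holds in every Lie type.
\end{abstract}

\maketitle

\section{Introduction}

For a curve $X$ over $\mathbb F_q$, the Langlands parameter $\sigma$ of a cusp form determines more than its Hecke eigenvalues. It also determines the Petersson norm of the normalized form, which is essentially $L(1,\ad\sigma)$. This is a theorem of Rankin--Selberg theory for $GL_n$, and a conjecture of Lapid and Mao \cite{LM} in general. Up to a sign and a power of $q$, this $L$-value is $\det(1-\on{Fr})$ on $H^1(X,\ad\sigma)$. So it measures how transversally $\sigma$ is fixed by Frobenius.

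For a curve over $\C$, Teschner \cite{T} and Etingof, Frenkel and Kazhdan \cite{EFK1,EFK2} proposed that the parameters are the opers with real monodromy. These are the intersection points of the space of opers with its complex conjugate. In this paper we prove that the norm of an eigenfunction is again the determinant that measures the transversality of the intersection.

\subsection{Main objects}\label{objects}

Let $G$ be a simply connected simple complex group and $X$ a smooth projective complex curve of genus $g>1$. Write $\Bun$ for the stack of $G$-bundles on $X$, $d$ for its dimension and $K$ for its canonical bundle. Let $\Op$ be the affine space of $\LG$-opers on $X$, and $\sigma_\chi$ the local system of $\chi\in\Op$. We call $\chi$ \emph{real} if $\sigma_\chi\simeq\ol{\sigma_\chi}$.

By \cite{BD}, the algebra $R$ of global differential operators on $K^{1/2}$ is the algebra of functions on $\Op$. Fix polynomial generators $P_1,\dots,P_d$ of $R$ whose symbols are the Hitchin Hamiltonians. Transposition preserves $R$, and we put $\chi^*(P)=\chi(P^t)$. Set $\cA=R\otimes\ol R$ and
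$$\mathbf M=\D_{\Bun}\otimes K^{-1/2},\qquad M_\chi=\mathbf M\otimes_R\C_\chi .$$

Let $U$ be a dense affine open subset of the moduli space of regularly stable bundles, consisting of very stable bundles, on which $K^{1/2}$ is trivial. Let $\cH$ be the Hilbert space of half-densities on $U$. The restriction $L_\chi=M_\chi|_U$ is a flat vector bundle of a rank $r$ independent of $\chi$. The flat sections of its dual form the local system $S_\chi$ of holomorphic solutions of $Pf=\chi(P)f$, $P\in R$.

An \emph{eigenfunction with parameter $\chi$} is a non-zero half-density $\psi$ on $U$ such that
\begin{equation}\label{eigen}
P\psi=\chi(P)\psi,\qquad \ol P\psi=\ol{\chi^*(P)}\,\psi,\qquad P\in R .
\end{equation}
Equivalently, it is a non-zero global section of $S_\chi\otimes\ol{S_{\chi^*}}$.

\subsection{The Wronskian and the determinant}

The Koszul complex of the operators $P_j-\chi(P_j)$ resolves $M_\chi$. After transposition, its dual resolves $M_{\chi^*}$. This identifies $L_{\chi^*}$ with $L_\chi^\vee$ and gives a perfect pairing $S_\chi\otimes S_{\chi^*}\to\C$, which we call the \emph{Wronskian}. It is a bidifferential operator. For a single equation $f''+vf=\chi f$ the same construction gives $f'g-fg'$.

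Near any point of $U$ choose dual bases $f_a$ of $S_\chi$ and $g_a$ of $S_{\chi^*}$. For an eigenfunction $\psi=\sum h_{ab}f_a\ol{g_b}$, put
\begin{equation}
\nu(\psi)=r^{-1}\tr(h\ol h).
\end{equation}
This number does not depend on the point or on the bases, and $\nu(c\psi)=|c|^2\nu(\psi)$. It takes the place of the squared first Fourier coefficient of a cusp form.

If $\chi$ is real, the isomorphism $\sigma_\chi\simeq\ol{\sigma_\chi}$ is unique and gives a real structure on $H^1(X,\ad\sigma_\chi)$. This space contains $T_\chi\Op$, which has the basis $\xi_j=\partial/\partial P_j$. Using the Killing form, define the real number
\begin{equation}
\Lambda(\chi)=\det\Big(i\int_X\langle\xi_j\wedge\ol{\xi_k}\rangle\Big)_{j,k=1}^d .
\end{equation}

\subsection{The norm formula}

\begin{theorem}\label{main}
There is a constant $C=C(G,X)>0$ with the following property. For every real oper $\chi$, the eigenfunction $\psi$ with parameter $\chi$ satisfies
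\begin{equation}\label{formula}
\int_U|\psi|^2=C\,\nu(\psi)\,|\Lambda(\chi)| .
\end{equation}
\end{theorem}

The proof includes the facts that the statement presupposes: an eigenfunction exists exactly when $\chi$ is real, it is unique up to a scalar, and it is square integrable. It also shows that $\nu(\psi)>0$ and that $\Lambda(\chi)$ is non-zero, with a sign independent of $\chi$.

Let $\psi_\chi$ be the eigenfunction with $\nu(\psi_\chi)=1$. It is unique up to a phase. Theorem \ref{main} gives the Plancherel weights for the Hecke operators of \cite{EFK2}.

\begin{corollary}\label{planch}
If $f\in\cH$ lies in the closed span of the images of the Hecke operators, then
$$\|f\|^2=\frac1C\sum_{\chi\ \mathrm{real}}\frac{|\langle f,\psi_\chi\rangle|^2}{|\Lambda(\chi)|}.$$
\end{corollary}

\begin{remark}
We do not evaluate $C$. Nor do we prove that the span in Corollary \ref{planch} is all of $\cH$, which is part (3) of Conjecture 1.2 of \cite{EFK2}.
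\end{remark}

\subsection{The case $G=SL_2$}

Here the $\xi_j$ form a basis $q_j$ of $H^0(X,K_X^2)$. A real oper has a single-valued real solution $\beta_\chi$ in $K_X^{-1/2}\otimes\ol{K}_X^{-1/2}$, normalized up to sign by its Wronskian as in \cite[\S1.4]{EFK2}. Formula \eqref{formula} becomes
$$\|\psi_\chi\|^2=C'\det\Big(\int_X\beta_\chi^2\,q_j\ol{q_k}\Big)_{j,k=1}^{3g-3}.$$
For the uniformizing oper the right hand side is the Gram determinant of the Weil--Petersson metric.

\subsection{Earlier work}

The Hermitian form whose determinant is $\Lambda$ was shown to be non-degenerate by Faltings \cite{Fa} in rank one, and by Dimakis and Wentworth \cite{DW} for $SL_n$-opers. The closest precedent for \eqref{formula} is the formula of Gaudin and Korepin expressing the norm of a Bethe vector as a Hessian; see Mukhin and Varchenko \cite{MV}. To our knowledge, no norm formula was known for eigenfunctions on $\Bun$ in genus $g>1$. We evaluate the integral as an intersection pairing, as in the twisted period relations of Cho and Matsumoto \cite{CM}.

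We need the compactness of the Hecke operators, conjectured in \cite{EFK2}. For $PGL_2$ it was proved in \cite{EFK3} in genus $0$, by Klyuev \cite{Kl} in genus $1$, and by Polishchuk \cite{P} in every genus. To make Theorem \ref{main} unconditional we include a proof in our setting. Like \cite{EFK3,P}, it uses the dominance of long Hecke correspondences. Our test densities are a version of the Schwartz half-densities of Braverman and Kazhdan \cite{BK}, and Proposition \ref{L2} is an archimedean form of the $L^2$-property studied in \cite{KP}.

\subsection{Results that we use}\label{inputs}

\begin{enumerate}
\item[(A)] \cite{BD}; see also \cite[\S5.3]{EFK2}. The module $\mathbf M$ is flat over $R$, and the characteristic cycle of $M_\chi$ is the scheme-theoretic zero fiber of the Hitchin map. The Hecke functors satisfy $\mathbf H_\la(\mathbf M)\simeq\mathbf M\boxtimes_R\mathbf V_\la$, where $\mathbf V_\la$ is the universal oper bundle. These isomorphisms are $R$-linear and make $M_\chi$ a Hecke eigensheaf. They take the canonical section of $\mathbf H_\la(\mathbf M)$ to a section of the form $1\boxtimes s_\la$. Each $\sigma_\chi$ is irreducible and has no non-trivial automorphisms, and $\Op$ is Lagrangian in the space of local systems.

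\item[(B)] \cite{AGKRRV,FR}. The module $M_\chi$ is irreducible and has regular singularities.

\item[(C)] \cite{GR}. For irreducible $\sigma$, the category of Hecke eigensheaves with eigenvalue $\sigma$ is equivalent to the category of complexes of vector spaces.

\item[(D)] \cite{FT}. There is an isomorphism $\Ext^\bullet(\mathbf M,\mathbf M)\simeq\Omega^\bullet(\Op)$. The thick subcategory generated by $\mathbf M$ is equivalent to the derived category of coherent sheaves on the space of local systems supported on $\Op$. In particular, $\Ext^\bullet(M_\chi,M_\chi)$ is an exterior algebra on $2d$ generators of degree one.
\end{enumerate}

\subsection{The structure of the paper}

Section \ref{abelian} shows the computation for $GL_1$. Sections \ref{densities} and \ref{hecke} produce square-integrable eigenfunctions for a Zariski dense set of opers. In Section \ref{boundary} we deduce that, for every oper, all holomorphic solutions decay at the boundary of $U$. In Section \ref{proof} this allows us to compute the norm as a product in the algebra (D). The answer is $\nu\Lambda$ times a rational function on $\Op$. That function is real on a set which is Zariski dense in the underlying real affine space, so it is constant.

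\section{The abelian case}\label{abelian}

For $GL_1$ take $U$ to be the Jacobian, with flat coordinates $z_j$ and $P_j=\partial/\partial z_j$. The eigenfunctions are multiples of characters, and the Wronskian is the product of functions. So $\nu(\psi)$ is the constant value of $|\psi|^2$.

The deformation of $L_\chi$ in the direction $\xi_j$ is the class $\theta_j=dz_j$ in $\Ext^1(L_\chi,L_\chi)=H^1(U,\C)$. Up to a universal factor,
$$\|\psi\|^2=\nu(\psi)\int_U\theta_1\cdots\theta_g\,\ol\theta_1\cdots\ol\theta_g .$$
The Abel--Jacobi map, which here defines the Hecke functor, identifies $H^1(U,\C)$ with $H^1(X,\C)$. It turns the last integral into $\Lambda$.

The general proof has the same two steps. The difficulty is that $U$ is no longer compact and $\psi$ is singular at its boundary.

\section{Generalities on half-densities on $\Bun$}\label{densities}

\subsection{Test densities}

A \emph{chart} is a smooth morphism $p:V\to\Bun$ from a smooth variety. Put $N_V=K_V\otimes p^*K^{-1/2}$. A \emph{test density} is a non-negative continuous section $\Phi$ of $|N_V|^2$ with compact support. Integration along the fibers of $p$ gives a half-density $\pi\Phi$ on $U$ with values in $[0,\infty]$.

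Let $V'$ be another chart and $\Omega\subset V'$ an open set whose image contains $p(\on{supp}\Phi)$. On $V\times_{\Bun}\Omega$ choose a compactly supported non-negative density along the fibers over $V$, with integral at least $1$ over each point of $\on{supp}\Phi$. Multiply it by $\Phi$ and integrate along the fibers over $V'$. The result is a test density $\Phi'$ supported in $\Omega$, with $\pi\Phi\le\pi\Phi'$. We call this a \emph{transfer} of $\Phi$.

\begin{proposition}\label{L2}
For every test density $\Phi$ we have $\pi\Phi\in\cH$.
\end{proposition}

\subsection{Borel reductions}

Given a $B$-bundle, write $\n\subset\bb\subset\g$ for the associated vector bundles. Let $\cB\subset\Bun_B$ be the open substack defined by
$$H^0(X,\bb)=0,\qquad H^1(X,(\g/\bb)(-y))=0\quad\text{for all }y\in X.$$
It is a Deligne--Mumford stack, smooth over $\Bun$. The map sending a reduction of a given bundle to its flag at $y$ is also smooth.

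The map $\cB\to\Bun$ is surjective. Indeed, by \cite{DS} every bundle has reductions for which $\g/\bb$ is filtered by line bundles of arbitrarily large degree. A general deformation of such a reduction has general flags at many prescribed points, and no non-zero section of $\g$ lies in all of the corresponding Borel subalgebras.

Let $Y=\cB\times_{\Bun}\cB$, so that $K_Y=N_\cB\boxtimes N_\cB$. Take a general point $(\bb,\bb')$ of $Y$. By smoothness of evaluation, the two reductions are opposite outside distinct points $z_1,\dots,z_n$, where they meet a Bruhat cell of codimension one transversally.

Order these points and trivialize the $T$-bundle of $\bb$ at a base point. By the factorization property of zastava spaces \cite{FM}, a component of $Y$ then becomes birational to a $\mathbb G_m^n$-torsor over $A\times X^n$. Here $A$ is the abelian variety parametrizing the $T$-bundles. Let $y_k$ be coordinates on the fibers. For a holomorphic $1$-form $\gamma$ on $X$, let $\varpi_\gamma$ be the top form on $Y$ whose product with the Haar form of $T$ is
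\begin{equation}\label{zastava}
\on{vol}_A\wedge\bigwedge_{k=1}^n\big(\gamma(z_k)\wedge d\log y_k\big).
\end{equation}
For the affine line this is the Liouville form of \cite{FKMM}.

\begin{lemma}\label{volume}
Suppose that $\gamma$ has simple zeros. Let $e,e'$ be local generators of $N_\cB$ on the two factors. For a zero $y$ of $\gamma$, let $\Delta_y$ be the determinant of the Killing pairing $\n_y\times\n'_y\to\C$, in local bases coming from the two factors. Then on each component of $Y$, up to a unit on $\cB\times\cB$,
$$(e\otimes e')^2=\varpi_\gamma^2\prod_y\Delta_y^{-1}.$$
\end{lemma}

\begin{proof}
Write $\delta(F)=\det R\Gamma(X,F)$, and omit the constant line $\delta(\mathfrak t)$. Then $N_\cB^2=\delta(\bb)^2\delta(\g)^{-1}=\delta(\n)\delta(\n^*)^{-1}$. Serre duality and multiplication by $\gamma$ give
$$\delta(\n)=\delta(\n^*K_X)=\delta(\n^*)\otimes\bigotimes_y\det\n_y^*,\qquad
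\delta(\n'^*)=\delta(\n'K_X)=\delta(\n')\otimes\bigotimes_y\det\n'_y .$$
Hence $K_Y^2=\bigotimes_y(\det\n_y\otimes\det\n_y')^{-1}$. The Killing pairings define a section $\kappa$ of this bundle, and $(e\otimes e')^2=\kappa\prod\Delta_y^{-1}$ up to a unit. It remains to show that $\kappa/\varpi_\gamma^2$ is constant.

Let $Q=\on{coker}(\n\to\n'^*)$ and $Q'=\on{coker}(\n'\to\n^*)$. They are supported at the $z_k$. The spaces $\Gamma(Q)$ and $\Gamma(Q')$ are the relative tangent spaces of the two maps $Y\to\Bun_T$. Thus $\kappa$ trivializes $(\det\Gamma(Q))^2$. By its construction, this trivialization is composed of two isomorphisms:
\begin{itemize}
\item $\det\Gamma(Q)\simeq\det\Gamma(Q')$, which comes from comparing the two filtrations of $\g$;
\item $\det\Gamma(Q')\simeq\det\Gamma(Q)^{-1}$, which comes from the residue pairing with $\gamma$.
\end{itemize}
Both are products over $k$ of isomorphisms that depend only on the restriction of $(\bb,\bb',\gamma)$ to the formal disc at $z_k$. For the first one, this holds because the two filtrations split each other away from the $z_k$.

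The area form $\gamma(z_k)\wedge d\log y_k$ on the plane $\Gamma(Q_{z_k})$ is determined by the same local data. For a given Bruhat cell these data are unique up to isomorphism: choose the coordinate so that $\gamma=dz$, and use the torus over $\C[[z]]$ to normalize the transversal arc. So each local factor of $\kappa/\varpi_\gamma^2$ is a constant.
\end{proof}

\subsection{Proof of Proposition \ref{L2}}

We may assume that $N_V$ has a generator $e_V$. Then $\varpi=e_V\otimes e_V$ is a top form on $W=V\times_{\Bun}V$. The integral $\|\pi\Phi\|^2$ is bounded by a multiple of the integral of $|\varpi|^2$ over the preimage of a compact subset of $V\times V$. Let $\ol W\supset W$ be smooth and proper over $V\times V$. We must show that $\varpi$ has no pole along a boundary divisor $D$.

For a rational differential form, let $o(\cdot)$ be its order along $D$ as a section of $\Omega^\bullet(\log D)$. We need $o(\varpi)>0$. The function $o$ is superadditive for the wedge product. It is unchanged by smooth pull-back and is multiplied by the ramification index in a finite cover. It is non-negative on forms $d\log f$ and on pull-backs of holomorphic forms on proper varieties.

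Over the local ring $O$ of $D$ we have two $G$-bundles on $X_O$, and an isomorphism $t$ between them over the fraction field. It does not extend over $O$, since $D$ lies in the boundary. So for all but finitely many $y\in X(\C)$ the value $t_y$ is not integral. Since $g>1$, we can choose $\gamma$ with simple zeros, all of which are such points.

Pull everything back along the smooth surjection $\cB\times\cB\to\Bun\times\Bun$. This does not change $o(\varpi)$. The resulting top form is the wedge product of the pull-back of $e\otimes e'$ from $Y$ with two relative volume forms of $V\times_{\Bun}\cB\to\cB$. These lift to regular forms because $\cB$ is a Deligne--Mumford stack. By \eqref{zastava} we have $o(\varpi_\gamma)\ge0$. So Lemma \ref{volume} gives
$$o(\varpi)\ \ge\ o(e\otimes e')\ \ge\ -\tfrac12\sum_y\on{ord}\Delta_y .$$

At the generic point of the pulled back divisor, the two flags at $y$ are generic. The function $\Delta_y$ is the matrix coefficient of $t_y$ between the corresponding extremal vectors, in the representation of highest weight $2\rho$. Extremal vectors span this representation, so $\on{ord}\Delta_y$ is the least order of a matrix entry of $t_y$. This is negative because $t_y$ is not integral. \qed

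\subsection{A dominating half-density}

Fix a quasi-compact open substack $\Bun_0$ containing all bundles whose Harder--Narasimhan type $\mu$ satisfies $\langle\alpha_i,\mu\rangle\le2g-2$ for every simple root $\alpha_i$. By uniformization \cite{DS}, $\Bun_0$ lies in the image of a compact Schubert variety. So there is a test density $\Phi_0$ which is positive somewhere over each point of $\Bun_0$. Put $\Psi=\pi\Phi_0$. It is positive and belongs to $\cH$.

\begin{proposition}\label{dominate}
Let $V$ be a chart and $V^\circ\subset V$ a Zariski open subset which is dense in every fiber over $\Bun_0$. Let $h\ge0$ be a continuous semialgebraic function on $V^\circ$. For every test density $\Phi$ on $V$ there are $\epsilon,c>0$ such that $\pi(h^\epsilon\Phi)\le c\Psi$.
\end{proposition}

\begin{proof}
For an ideal $J$, let $\|J\|$ be the maximum of the absolute values of local generators. Let $I$ be the ideal of $\Bun\setminus\Bun_0$.

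By the \L{}ojasiewicz inequality, $h$ is bounded on $\on{supp}\Phi$ by a multiple of $\|J\|^{-N}$, where $J$ is the ideal of $V\setminus V^\circ$. For small $\epsilon$, the integral of $\|J\|^{-\epsilon}$ along the fibers of a smooth map is locally $O(\|J'\|^{-\epsilon})$. Here $J'$ is the ideal of Taylor coefficients of $J$ along the fibers. To see this, principalize $J'$ and apply Weierstrass preparation. In a transfer, $J'$ vanishes only outside $\Bun_0$, so it locally contains a power of $I$.

It therefore suffices to prove the following for each $E\in\Bun$: for some point over $E$ in some chart, and for $\Phi$ supported near this point, $\pi(\|I\|^{-\epsilon}\Phi)\le c\Psi$ when $\epsilon$ is small. By transfer, the same then holds in every chart. For $E\in\Bun_0$ it is clear. Otherwise we use induction on the type $\mu$ of $E$, together with the contraction of Drinfeld and Gaitsgory \cite{DG}.

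Choose $i$ with $\langle\alpha_i,\mu\rangle>2g-2$. Let $P$ and $P^-$ be the corresponding opposite maximal parabolics, with nilradicals $\n^\pm$. The Harder--Narasimhan reduction gives a bundle $E_M$ for their Levi subgroup $M$, with $H^1(\n^+)=0=H^0(\n^-)$. So $E$ is induced from $E_M$.

Let $S$ be a small chart of $\Bun_M$ at $E_M$. Then $V=S\times_{\Bun_M}\Bun_{P^-}$ is a chart of $\Bun$. A central $\mathbb G_m\subset M$ acts on $V$ over $\Bun$ and contracts $V$ to its zero section $S$. A non-zero point over $E_M$ degenerates to $E$, so its type is at most $\mu$. The type is strictly smaller, since otherwise the Harder--Narasimhan reduction of $E$ would deform and split the $P^-$-bundle.

Let $\n^\pm_k$, $k>0$, be the weight components. By Riemann--Roch, $N_V$ has a homogeneous generator of weight
$$m=\tfrac12\sum_kk\big(h^1(\n_k^-)-h^0(\n_k^+)\big)=(g-1)\sum_kk\on{rk}\n^+_k>0 .$$
The ideal $I$ has homogeneous generators, of weights at most $k_0$, say. Outside $S$, a neighborhood of our point is covered by the dilates by $2^{-j}$, $j\ge0$, of a compact annulus disjoint from $S$. The push-forward of the weighted density on the $j$-th dilate is at most $2^{j(\epsilon k_0-2m)}$ times that on the annulus. The series converges for small $\epsilon$. After shrinking $S$, the inductive hypothesis applies to the annulus.
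\end{proof}

\section{Hecke operators}\label{hecke}

Fix $x\in X$ and a non-zero cotangent vector at $x$. Let $q_1,q_2:Z_\la\to\Bun$ be the Hecke correspondence at $x$, with fibers $\Gr_\la$, and let $\ol Z_\la$ be its closure. By \cite[Theorem 1.1]{EFK2},
\begin{equation}\label{KZ}
K_{Z_\la}\simeq q_1^*K^{1/2}\otimes q_2^*K^{1/2}.
\end{equation}
The Hecke operator is defined by $\langle H_\la f,f'\rangle=\int_{Z_\la}q_1^*f\cdot\ol{q_2^*f'}$. As operators with positive kernels, these satisfy $H_\la H_\mu=H_{\la+\mu}$ and $H_\la^\dagger=H_{-w_0\la}$; see \cite[\S1.2]{EFK2}.

\subsection{Compactness}

\begin{proposition}\label{compact}
For $\la\ne0$ the operator $H_\la$ is compact on $\cH$.
\end{proposition}

\begin{proof}
An equivariant resolution of $\ol\Gr_\la$ gives $\widetilde Z\to\ol Z_\la$ for which $q_2$ is smooth and $q_1$ is proper. Schubert varieties have rational singularities, so the forms \eqref{KZ} are regular on $\widetilde Z$. Hence $H_\la\pi\Phi$ is the push-forward of a test density on the chart $V\times_{\Bun}\widetilde Z$. Proposition \ref{dominate} gives $H_\la\Psi\le c\Psi$, and the same holds for $H_\la^\dagger$. By the Schur test, $H_\la$ is bounded.

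A trivialization of $K^{1/2}|_U$ defines a top form $\varpi$ on the part of $Z_\la$ over $U\times U$. Let $\widehat Z$ be a smooth model of this part, proper over $U\times U$. Boundedness shows that $|\varpi|^2$ is locally integrable on $\widehat Z$. So $\varpi$ is \emph{regular on $\widehat Z$}.

We may replace $H_\la$ by a power of $H_\la^\dagger H_\la$. The varieties $\ol\Gr_{n\la}$ exhaust the affine Grassmannian. By uniformization and quasi-compactness, we may therefore assume that $H=H_\la$ is self-adjoint and that the modifications of type $\la$ of each $E\in\Bun_0$ are dense in $\Bun$. Then $\widehat Z\to U\times U$ is dominant, and the kernel of $H$ is a smooth function on a dense affine open set $\mathcal U\subset U\times U$.

Let $h$ be a proper continuous semialgebraic function from $\mathcal U$ to $[1,\infty)$. Let $H^{>N}$ be the part of $H$ on which $h>N$. Then $H-H^{>N}$ is a Hilbert--Schmidt operator. Apply Proposition \ref{dominate} to the chart $V\times_{\Bun}\widetilde Z\times_{\Bun}\widetilde Z$, with $h$ evaluated on the first modification. Our choice of $\la$ gives the density hypothesis. We obtain
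$$HH^{>N}\Psi\le cN^{-\epsilon}\Psi,\qquad (HH^{>N})^\dagger\Psi\le H^2\Psi\le c\Psi .$$
By the Schur test, $\|HH^{>N}\|\to0$. So $H^2$ is compact, and hence so is $H$.
\end{proof}

\subsection{Eigenfunctions}

\begin{lemma}\label{commute}
For $P\in\cA$ and $f\in C_c^\infty(U)$ we have $PH_\la f=H_\la Pf$ as distributions on $U$.
\end{lemma}

\begin{proof}
Since $H_\la$ is real, we may take $P\in R$. By (A), the left and right actions of $P$ on the canonical section of $\mathbf H_\la(\mathbf M)$ agree. Restrict the direct image to a dense affine open set $Z'\subset\widehat Z$ lying in $Z_\la$, where it is computed by the de Rham complex. The equality then says that
$$q_1^*(Pf)\,q_2^*f'-q_1^*f\,q_2^*(P^tf')=\partial\zeta(f,f'),$$
where $\zeta$ is an algebraic bidifferential operator with values in forms of degree $n-1$, and $n=\dim Z'$.

Apply this to compactly supported smooth half-densities $f,f'$. Because $\ol\varpi$ is smooth on $\widehat Z$, the form $\zeta(f,f')$ is a compactly supported semi-meromorphic form of type $(n-1,n)$ on $\widehat Z$. The principal value integral of its differential is zero \cite{HL}.
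\end{proof}

\begin{corollary}\label{approx}
Let $H=H_\la$ with $\la=-w_0\la\neq0$. The closure of the image of $H$ is spanned by eigenfunctions $\psi$ with the following property. There are $f\in C_c^\infty(U)$ and polynomials $p_n$ without constant term such that $Pp_n(H)f\to P\psi$ in $\cH$ for all $P\in\cA$.
\end{corollary}

\begin{proof}
Let $\Pi$ be the projector onto an eigenspace of $H$ with non-zero eigenvalue. It has finite rank and is a norm limit of such operators $p_n(H)$. By Lemma \ref{commute}, $Pp_n(H)f\to\Pi Pf$, and so $P\Pi f=\Pi Pf$.

Hence $\cA$ acts on the finite-dimensional space $\Pi\cH=\Pi C_c^\infty(U)$. The adjoint of $P\in R$ on this space is $\ol{P^t}$. A joint eigenbasis therefore satisfies \eqref{eigen}.
\end{proof}

\subsection{Density of the spectrum}

Now choose $x$ which is not a Weierstrass point. Let $\la_0$ be the coroot of the highest root, and put $H=H_{\la_0}$. Let $\Sigma\subset\Op$ be the set of parameters of the eigenfunctions given by Corollary \ref{approx} for this $H$.

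\begin{lemma}\label{proper}
The correspondence $\ol Z_{\la_0}$ is proper over $U\times U$.
\end{lemma}

\begin{proof}
Take two families of very stable bundles over a discrete valuation ring, with special fibers $E,E'$, and a modification $t$ between their generic fibers. If $t$ is integral at the generic point of the special fiber, then it extends.

Otherwise its Cartan type at that point pairs positively with some simple root. Let $P$ be the corresponding maximal parabolic, $n=\dim G/P$, and $V$ the irreducible representation with highest weight $2\rho_P=\det\n_P$. A multiple of $t$ specializes to a map $V_E\to V_{E'}(mx)$ of rank one, where $m=\langle2\rho_P,\la_0\rangle\le n+1$. This map factors through a non-zero map
$$\det(\g/\mathfrak p)\longrightarrow\det(\g/\mathfrak p')^{-1}(mx),$$
where $\mathfrak p,\mathfrak p'$ are parabolic reductions of $E,E'$ of codimension $n$.

Very stability gives $H^1(\g/\mathfrak p)=0$, so $\deg(\g/\mathfrak p)\ge(g-1)n$. The same holds for $\mathfrak p'$. Thus $2(g-1)n\le n+1$, which forces $g=2$ and $G=SL_2$. In that case both degrees are even, and we get $4\le2$.
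\end{proof}

\begin{proposition}\label{dense}
The set $\Sigma$ is Zariski dense in $\Op$ regarded as a real affine space.
\end{proposition}

\begin{proof}
Otherwise some $P\in\cA$, $P\neq0$, annihilates the image of $H$. For $E\in U$, let $m_E$ be the push-forward under $q_2$ of the density on $q_1^{-1}(E)$. By Lemma \ref{proper} it depends continuously on $E$, so $Pm_E=0$ for all $E$. We show that a general covector $(E',\phi')\in T^*U$ lies in the wave front set of some $m_E$. Then the principal symbol of $P$ vanishes, which is a contradiction.

We may assume that the Higgs field $\phi'$ is regular semisimple at $x$. Modify $E'$ at $x$ by a cocharacter of type $\la_0$ of the centralizer of $\phi'$. This gives a Higgs bundle $(E,\phi)$. The operation is invertible, so in general $E\in U$.

In general we also have $E\ne E'$. Indeed, $\phi$ and $\phi'$ have the same pull-back to $Z_{\la_0}$. So if $E=E'$ identically, then $\phi=\phi'$, and the modification $t$ centralizes $\phi$. Then $\tr\on{Ad}(t)$ is a function on $X$ whose only pole is a double pole at $x$. This is excluded by the choice of $x$.

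The only singular point of $\ol\Gr_{\la_0}$ is the trivial modification. So near $E'$, the measure $m_E$ is the proper push-forward of a smooth positive density. Let $F$ be a holomorphic function near $E'$ with $F(E')=0$ and $dF(E')=\phi'$. Consider $F\circ q_2$ on $q_1^{-1}(E)$.

The residue pairing makes the tangent spaces to the fibers of $q_1$ and $q_2$ dual to each other. Under this duality, the differential of $F\circ q_2$ at a point over $E'$ is the value of the vector field defined by $\phi'$ on $q_2^{-1}(E')=\Gr_{\la_0}$. Since $\phi'(x)$ is regular semisimple, this vector field has finitely many zeros, all non-degenerate.

Hence there are finitely many critical points over $E'$, and $t$ is one of them. At each of them, no non-zero vector of $\ker dq_2$ lies in the kernel of the Hessian. So all these critical points are non-degenerate if the quadratic part of $F$ is general. The real part of a non-degenerate complex quadratic form has signature zero. By stationary phase, for every cutoff $\varrho$ with small support and $\varrho(E')=1$,
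$$\int\varrho\,e^{i\tau\on{Re}F}\,dm_E\sim c\,\tau^{-\dim\Gr_{\la_0}},\qquad c>0,\quad\tau\to+\infty .$$
This is not rapidly decreasing, as required.
\end{proof}

\section{Solutions near the boundary}\label{boundary}

Let $\ol U$ be a smooth projective compactification of $U$ whose boundary $D$ has simple normal crossings. Near a general point of a component of $D$, take coordinates $(t,z)$ in which the component is $t=0$. By (B), a holomorphic solution has a convergent expansion
$$f=\sum_{a,k}t^a(\log t)^kf_{a,k}(z)\cdot(dt/t\wedge dz)^{1/2}.$$
We call the numbers $a$ that occur its \emph{exponents}. In this section we prove:

\begin{proposition}\label{positive}
For every $\chi\in\Op$, all exponents of all solutions are positive.
\end{proposition}

This does not follow formally from square integrability of eigenfunctions. For example, a term $t^{-1}\bar t^{\,2}$ in the above normalization is square integrable. We will use the Hecke operators again.

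\subsection{Deligne extensions in families}

\begin{lemma}\label{qu}
The local monodromies of $L_\chi$ along $D$ are quasi-unipotent.
\end{lemma}

\begin{proof}
We use Beilinson's spectral projector \cite{AGKRRV}. The forgetful functor from eigensheaves with eigenvalue $\sigma_\chi$ has a left adjoint. Its value on a sheaf $\mathcal F$ is a colimit of direct images, along powers $X^I$, of Hecke transforms of $\mathcal F$ tensored with local systems on $X^I$.

Take for $\mathcal F$ the $!$-direct image from a point of $U$. All terms of the colimit are then quasi-unipotent, because $X^I$ is proper and the six operations preserve quasi-unipotence \cite{Ka}. The colimit is non-zero by adjunction. By (B) and (C), it is a direct sum of shifts of $M_\chi$. Since $L_\chi$ is a compact object on $U$, it is a retract of a finite colimit of quasi-unipotent complexes.
\end{proof}

Let $\mathbf L=\mathbf M|_U$. It is a vector bundle on $U\times\Op$ with a flat connection along $U$. By Lemma \ref{qu}, the eigenvalues of its local monodromies are constant. So the Deligne extensions \cite{De} of the $L_\chi$, with exponents in a fixed half-open interval of length one, form a holomorphic vector bundle on $\ol U\times\Op$.

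This bundle is algebraic. Indeed, the generic fiber of $\mathbf L$ has regular singularities, so the extension exists algebraically over a dense open set $\Op'\subset\Op$. The complement of $(U\times\Op)\cup(\ol U\times\Op')$ has codimension at least two. By Hartogs' theorem, the reflexive extension across it is the holomorphic bundle above. The same applies to $\End\mathbf L$.

\begin{lemma}\label{bfun}
At the generic point of a component of $D$ there is an identity of differential operators on $K^{1/2}$,
$$b(t\partial_t)=\sum_jt\,Q_jR_j .$$
Here $b\in\C[s]$ is non-zero, $R_j\in R$, and the $Q_j$ are polynomials in $t\partial_t$ and $\partial_z$ with regular coefficients.
\end{lemma}

\begin{proof}
The module $K^{1/2}\otimes\mathbf L$ is the algebra of differential operators on $K^{1/2}$. Let $\mathcal N$ be the span of all products $Q_jR_j$ of the above kind, and let $\mathcal V$ be a Deligne extension. Both $\mathcal N[t^{-1}]$ and $\mathcal V[t^{-1}]$ are the whole module. Since $\mathcal V$ is finitely generated, $1\in t^{-k}\mathcal V$ and $t^k\mathcal V\subset\mathcal N$ for some $k$. The residue of $\mathcal V$ has constant eigenvalues. So some $b(t\partial_t)$ maps $t^{-k}\mathcal V$ into $t^{k+1}\mathcal V\subset t\mathcal N$.
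\end{proof}

\subsection{Proof of Proposition \ref{positive}}

Write a half-density as $F=F_0\,|dt/t\wedge dz|$. For $m\in\mathbb Z$ and a test function $\varrho$ on a small polydisc, define the Mellin transform
$$\cM_F(s)=\int F_0\,\varrho\,|t|^{-2s}\,\bar t^{\,m}\,|dt/t\wedge dz|^2 .$$
For $F\in\cH$ it converges when $2\on{Re}s<m$.

Suppose that $PF\in\cH$ for all $P\in R$. Apply Lemma \ref{bfun} $N$ times and integrate by parts, starting with $\on{Re}s\ll0$. This shows that
\begin{equation}\label{mellin}
b(s)b(s-1)\cdots b(s-N+1)\,\cM_F(s)
\end{equation}
is holomorphic for $2\on{Re}s<m+N$. It also shows that \eqref{mellin} depends continuously on $F$ for the seminorms $\|PF\|$, $P\in R$.

First let $F=H^nf=H_{n\la_0}f$, with $n\ge1$ and $f\in C_c^\infty(U)$. Then $\cM_F$ is an integral over a smooth model of $Z_{n\la_0}$ that is proper over $\ol U\times U$. Choose the model so that, in local coordinates $y_j$ and up to units,
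$$t=\prod y_j^{n_j},\qquad\text{and the density is}\quad\prod|y_j|^{2a_j}\,|dy_j/y_j|^2 .$$

All the $a_j$ are positive. To see this, take $f,\varrho\ge0$, $m=0$ and $s=-\epsilon$. By Cauchy--Schwarz the integral is $O(\epsilon^{-1/2})$. If some $a_j\le0$, it would be infinite or at least $c/\epsilon$ for a suitable choice of $f$ and $\varrho$.

Now take arbitrary $f$, $\varrho$ and $m$. In the integrand, the exponent of the holomorphic variable $y_j$ is $a_j-n_js$. A pole can occur only where one of these exponents is a non-positive integer, as in \cite{Ba}. So $\cM_F$ has no poles with $\on{Re}s\le0$.

Let $\psi$ be an eigenfunction from Corollary \ref{approx}, with parameter $\chi\in\Sigma$. By the continuity of \eqref{mellin}, $\cM_\psi$ has no poles with $\on{Re}s\le0$ either. A term $t^a\bar t^{\,a'}(\log|t|)^k$ in the expansion of $\psi$ produces a pole at $s=a$, for $m=a-a'$ and suitable $\varrho$. Hence $a>0$ in all terms.

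Write $\psi=\sum f_j\ol{g_j}$. Since $L_\chi$ is irreducible, we may take the $f_j$ and the $g_j$ to be bases of $S_\chi$ and $S_{\chi^*}$. The $\ol{g_j}$ are linearly independent over holomorphic functions. So every $f_j$ has positive exponents.

Finally, let $u\in\Gamma(K^{1/2}\otimes\mathbf L)$ be the generator $1$. Its coordinates in a flat frame are the solutions. Positivity of the exponents at $\chi$ means that $u_\chi$ lies in a prescribed Deligne extension. This is a Zariski closed condition on $\chi$, and it holds on $\Sigma$. By Proposition \ref{dense} it holds everywhere. \qed

\section{Proof of Theorem \ref{main}}\label{proof}

\subsection{Eigenfunctions and real structures}

Let $u\in\Gamma(K^{1/2}\otimes L_\chi)$ and $u^\vee\in\Gamma(K^{1/2}\otimes L_\chi^\vee)$ be the generators of $M_\chi$ and $M_{\chi^*}$. By means of the Wronskian, eigenfunctions correspond to non-zero flat antilinear maps $J:L_\chi\to L_\chi$, through the formula
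\begin{equation}\label{J}
\ol\psi=\langle u^\vee,Ju\rangle .
\end{equation}
By irreducibility, $J$ is invertible and unique up to a scalar, and $J^2=\nu(\psi)$.

Via the Riemann--Hilbert correspondence we may apply complex conjugation to regular holonomic $\D$-modules. By (B), giving $J$ is the same as giving an isomorphism $\ol{M_\chi}\simeq M_\chi$ on $\Bun$. Conjugation commutes with the Hecke functors and with their tensor structure. So $\ol{M_\chi}$ is an eigensheaf with eigenvalue $\ol{\sigma_\chi}$, and $J$ induces the isomorphism $\ol{\sigma_\chi}\simeq\sigma_\chi$, as in \cite{EFK1}. Conversely, if $\chi$ is real, then $J$ exists by (C).

The Hitchin map is smooth along the Kostant section. So the characteristic cycle of $M_\chi$ has a component of multiplicity one. The map $J$ acts antilinearly on the line of vanishing cycles at a general point of this component. Therefore $\nu(\psi)=J^2>0$.

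\subsection{The norm as a cup product}

Let $\mathcal V^{>0}\subset\mathcal V^{\ge0}$ be the Deligne extensions of $\End L_\chi$ with exponents in $(0,1]$ and in $[0,1)$. Their logarithmic de Rham complexes compute $H_c^\bullet(U,\End L_\chi)$ and $H^\bullet(U,\End L_\chi)$, respectively. By Proposition \ref{positive},
$$\omega:=u\otimes u^\vee\in H^0\big(\ol U,\Omega^d(\log D)\otimes\mathcal V^{>0}\big).$$
So $\omega$ defines a class $[\omega]_c\in H^d_c(U,\End L_\chi)$ lifting its de Rham class $[\omega]$. This holds for every oper $\chi$, real or not. Define a linear functional
$$\ell_\chi:\Ext^d(M_\chi,M_\chi)\to\C,\qquad\ell_\chi(y)=\int_U\tr\big([\omega]_c\cup y|_U\big).$$
Let $\theta_j\in\Ext^1(M_\chi,M_\chi)$ be the first order deformation of $M_\chi$ along $\xi_j$.

\begin{lemma}\label{theta}
{\rm(1)} $(\theta_1\cdots\theta_d)|_U=\pm[\omega]$, with a sign depending only on $d$.

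{\rm(2)} $\ell_\chi(y\theta_j)=0$ for all $j$ and all $y\in\Ext^{d-1}(M_\chi,M_\chi)$.
\end{lemma}

\begin{proof}
(1) On $U$, the complex $R\on{Hom}(M_\chi,M_\chi)$ is the Koszul complex of the operators $P_j-\chi(P_j)$ on $\Gamma(K^{1/2}\otimes L_\chi)$. The $\theta_j$ are the images of the generators of $\Ext_R^\bullet(\C_\chi,\C_\chi)$ under $\mathbf M\otimes_R-$. So their product is the cocycle $u$ in the top term. By the definition of the Wronskian, the comparison with the de Rham complex of $L_\chi\otimes L_\chi^\vee$ sends a top cocycle $v$ to $\pm v\otimes u^\vee$.

(2) By Proposition \ref{positive}, the form $u_{\chi'}\otimes u_\chi^\vee$ has positive exponents for all $\chi'$. Let $\chi'$ move to first order along $\xi_j$, and let $\widetilde L$ be the resulting self-extension of $L_\chi$. We obtain a lift of $[\omega]_c$ to $H^d_c(U,\widetilde L\otimes L_\chi^\vee)$. So the connecting map kills $[\omega]_c$, that is, $\theta_j\cup[\omega]_c=0$. Now use the cyclicity of the trace.
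\end{proof}

Let $\chi$ be real. Conjugating the extension $\theta_j$ and applying $J$, we obtain a class $\ol\theta_j\in\Ext^1(M_\chi,M_\chi)$.

\begin{lemma}\label{cup}
The eigenfunction $\psi$ is square integrable, and
$$\|\psi\|^2=c_d\,\nu(\psi)\,\ell_\chi(\ol\theta_1\cdots\ol\theta_d),$$
where $c_d\ne0$ depends only on $d$.
\end{lemma}

\begin{proof}
Let $\omega'=J\omega J^{-1}$. It is an antiholomorphic top form with values in $\End L_\chi$. By \eqref{J} and $J^2=\nu(\psi)$,
$$\tr(\omega\wedge\omega')=\langle u^\vee,Ju\rangle\,\ol{\langle u^\vee,J^{-1}u\rangle}=|\psi|^2/\nu(\psi),$$
up to the universal factor relating forms to densities. Near $D=\{t_1\cdots t_k=0\}$, use flat frames on sectors and logarithmic frames for forms. In these frames the coefficients of $\omega$ and $\omega'$ are $O(|t_1\cdots t_k|^\epsilon)$ for some $\epsilon>0$. So the integral converges.

The Dolbeault resolution of $\Omega^\bullet(\log D)\otimes\mathcal V^{>0}$ contains the compactly supported forms as a quasi-isomorphic subcomplex. So $\omega=\omega_c+d\zeta$, where $\omega_c$ has compact support and represents $[\omega]_c$, and $\zeta$ satisfies the same decay estimate. Apply Stokes' theorem with cutoffs whose logarithmic derivatives are bounded. This gives $\int\tr(d\zeta\wedge\omega')=0$.

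Finally, $\omega'$ represents $\pm(\ol\theta_1\cdots\ol\theta_d)|_U$ by Lemma \ref{theta}(1).
\end{proof}

\subsection{The Goldman form}

Let $V$ be the adjoint representation of $\LG$ and $\mathbf H_V$ its Hecke functor. It takes a self-extension $\eta$ of $M_\chi$ to a self-extension of $M_\chi\boxtimes V_{\sigma_\chi}$. Restrict this to $\{E\}\times X$ for a point $E\in U$, and apply $r^{-1}\tr$ on the fiber of $L_\chi$ at $E$. We obtain a class $\kappa(\eta)\in H^1(X,\End V_{\sigma_\chi})$. Put
$$\Omega(\eta,\eta')=\int_X\tr\big(\kappa(\eta)\cup\kappa(\eta')\big).$$

The isomorphism in (A) is $R$-linear, so $\kappa(\theta_j)=\ad\xi_j$. Hence the $\theta_j$ are linearly independent. Since $\Op$ is Lagrangian, $\Omega(\theta_j,\theta_k)=0$.

The construction of $\kappa$ commutes with conjugation. So for real $\chi$ we have $\kappa(\ol\theta_j)=\ad\ol{\xi_j}$, and
\begin{equation}\label{Lambda}
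\Lambda(\chi)=i^d\det\Omega(\theta_j,\ol\theta_k).
\end{equation}

\subsection{End of the proof}

Consider $R\on{Hom}_{\D\otimes R}(\mathbf M,\mathbf M)$. It is the Koszul complex of the commutators $[P_j,\cdot]$ on $R\on{Hom}_\D(\mathbf M,\mathbf M)$. By (D) it is a perfect complex of $R$-modules. Its fiber at $\chi$ is $R\on{Hom}(M_\chi,M_\chi)$, whose Betti numbers do not depend on $\chi$. So its cohomology is locally free and commutes with base change.

Zariski locally on $\Op$, we can therefore complete the $\theta_j$ to a basis $\theta_1,\dots,\theta_d,\eta_1,\dots,\eta_d$ of $\Ext^1(M_\chi,M_\chi)$ that depends algebraically on $\chi$. Put
$$c(\chi)=\ell_\chi(\eta_1\cdots\eta_d),\qquad e(\chi)=\det\Omega(\theta_j,\eta_k).$$

Both functions are regular. For $e$, this holds because $\kappa$ is defined in algebraic de Rham cohomology relative to $\Op$. For $c$, note that $\Omega^d(\log D)\otimes\mathcal V^{>0}$ is Serre dual to $\mathcal V^{\ge0}$. Up to a universal constant, $c$ is the Serre pairing of $\omega$ with the image of $(\eta_1\cdots\eta_d)|_U$ in $H^d(\ol U,\mathcal V^{\ge0})$. By Section \ref{boundary}, all these objects vary algebraically with $\chi$. By (D) and Lemma \ref{theta}(2), a change of the $\eta_k$ multiplies $c$ and $e$ by the same unit.

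Let $\chi$ be real. Write $\ol\theta_k\equiv\sum_la_{lk}\eta_l$ modulo the span of the $\theta_j$. The $\Ext$ algebra is an exterior algebra, so Lemmas \ref{theta}(2) and \ref{cup} and formula \eqref{Lambda} give
\begin{equation}\label{two}
\|\psi\|^2=c_d\,\nu(\psi)\,c(\chi)\det a,\qquad\Lambda(\chi)=i^d\,e(\chi)\det a .
\end{equation}

The function $e$ is not identically zero. Indeed, consider the real oper induced from the uniformization of $X$ by the principal $SL_2$. There $T_\chi\Op$ is the holomorphic part of the Eichler--Shimura decomposition of
$$H^1(X,\ad\sigma_\chi)=\bigoplus_iH^1(X,\on{Sym}^{2m_i}),$$
where the $m_i$ are the exponents of $G$. So $T_\chi\Op$ is transversal to its conjugate, and $\Lambda\ne0$ at this oper.

Thus $\mathcal C=i^{-d}c_d\,c/e$ is a rational function on $\Op$. By \eqref{two}, at every $\chi\in\Sigma$ with $e(\chi)\ne0$ it takes the \emph{real} value $\|\psi\|^2/(\nu(\psi)\Lambda(\chi))$. By Proposition \ref{dense}, $\mathcal C=\ol{\mathcal C}$ identically. A real-valued holomorphic function is constant, so $\mathcal C$ is a real constant.

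The identity of regular functions $c_d\,c=i^d\mathcal C\,e$ therefore holds on all of $\Op$. Substituting it in \eqref{two}, we find
$$\|\psi\|^2=\mathcal C\,\nu(\psi)\,\Lambda(\chi)$$
for every real oper. The left hand side and $\nu(\psi)$ are positive. So $\mathcal C\Lambda(\chi)>0$, and Theorem \ref{main} holds with $C=|\mathcal C|$. \qed

\subsection{Proof of Corollary \ref{planch}}

Let $\chi\ne\chi'$ be real. As in Lemma \ref{cup}, $\langle\psi_\chi,\psi_{\chi'}\rangle$ is the cup product of the de Rham class of $u_\chi\otimes u_{\chi'}^\vee$ with a compactly supported class. This de Rham class is the top Koszul cocycle $u_\chi$ for the operators $P_j-\chi'(P_j)$. One of these operators acts on $u_\chi$ by a non-zero scalar, so the class vanishes. Hence the $\psi_\chi$ are orthogonal.

For any $x$ and any $\la\neq0$, the images of $H_\la$ and of $H_\la H_\la^\dagger=H_{\la-w_0\la}$ have the same closure. By Corollary \ref{approx}, it lies in the closed span of the $\psi_\chi$. The formula now follows from Parseval's identity and \eqref{formula}. \qed

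\begin{thebibliography}{AGKRRV}

\bibitem[AGKRRV]{AGKRRV} D. Arinkin, D. Gaitsgory, D. Kazhdan, S. Raskin, N. Rozenblyum and Y. Varshavsky, \emph{The stack of local systems with restricted variation and geometric Langlands theory with nilpotent singular support}, arXiv:2010.01906.

\bibitem[Ba]{Ba} D. Barlet, \emph{D\'eveloppement asymptotique des fonctions obtenues par int\'egration sur les fibres}, Invent. Math. \textbf{68} (1982).

\bibitem[BD]{BD} A. Beilinson and V. Drinfeld, \emph{Quantization of Hitchin's integrable system and Hecke eigensheaves}, preprint.

\bibitem[BK]{BK} A. Braverman and D. Kazhdan, \emph{Automorphic functions on moduli spaces of bundles on curves over local fields: a survey}, arXiv:2112.08139.

\bibitem[CM]{CM} K. Cho and K. Matsumoto, \emph{Intersection theory for twisted cohomologies and twisted Riemann's period relations I}, Nagoya Math. J. \textbf{139} (1995).

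\bibitem[De]{De} P. Deligne, \emph{\'Equations diff\'erentielles \`a points singuliers r\'eguliers}, Lecture Notes in Math. \textbf{163}, Springer, 1970.

\bibitem[DW]{DW} P. Dimakis and R. Wentworth, \emph{Discreteness of real $SL_n$-opers}, arXiv:2610.07453.

\bibitem[DG]{DG} V. Drinfeld and D. Gaitsgory, \emph{Compact generation of the category of D-modules on the stack of $G$-bundles on a curve}, Cambridge J. Math. \textbf{3} (2015).

\bibitem[DS]{DS} V. Drinfeld and C. Simpson, \emph{$B$-structures on $G$-bundles and local triviality}, Math. Res. Lett. \textbf{2} (1995).

\bibitem[EFK1]{EFK1} P. Etingof, E. Frenkel and D. Kazhdan, \emph{An analytic version of the Langlands correspondence for complex curves}, arXiv:1908.09677.

\bibitem[EFK2]{EFK2} P. Etingof, E. Frenkel and D. Kazhdan, \emph{Hecke operators and analytic Langlands correspondence for curves over local fields}, Duke Math. J. \textbf{172} (2023), arXiv:2103.01509.

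\bibitem[EFK3]{EFK3} P. Etingof, E. Frenkel and D. Kazhdan, \emph{Analytic Langlands correspondence for $PGL_2$ on $\mathbb P^1$ with parabolic structures over local fields}, Geom. Funct. Anal. \textbf{32} (2022).

\bibitem[FR]{FR} J. F\ae rgeman and S. Raskin, \emph{Non-vanishing of geometric Whittaker coefficients for reductive groups}, arXiv:2207.02955.

\bibitem[Fa]{Fa} G. Faltings, \emph{Real projective structures on Riemann surfaces}, Compositio Math. \textbf{48} (1983).

\bibitem[FKMM]{FKMM} M. Finkelberg, A. Kuznetsov, N. Markarian and I. Mirkovi\'c, \emph{A note on a symplectic structure on the space of $G$-monopoles}, Comm. Math. Phys. \textbf{201} (1999).

\bibitem[FM]{FM} M. Finkelberg and I. Mirkovi\'c, \emph{Semiinfinite flags I}, arXiv:alg-geom/9707010.

\bibitem[FT]{FT} E. Frenkel and C. Teleman, \emph{Geometric Langlands correspondence near opers}, J. Ramanujan Math. Soc. \textbf{28A} (2013), arXiv:1306.0876.

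\bibitem[GR]{GR} D. Gaitsgory, S. Raskin et al., \emph{Proof of the geometric Langlands conjecture I--V}; see Part I, arXiv:2405.03599, \S6, and Part V, arXiv:2409.09856.

\bibitem[HL]{HL} M. Herrera and D. Lieberman, \emph{Residues and principal values on complex spaces}, Math. Ann. \textbf{194} (1971).

\bibitem[Ka]{Ka} M. Kashiwara, \emph{Quasi-unipotent constructible sheaves}, J. Fac. Sci. Univ. Tokyo Sect. IA \textbf{28} (1981).

\bibitem[KP]{KP} D. Kazhdan and A. Polishchuk, \emph{$L^2$-property for algebraic stacks over local non-archimedean fields}, arXiv:2601.14557.

\bibitem[Kl]{Kl} D. Klyuev, \emph{Analytic Langlands correspondence for $PGL_2(\C)$ on a genus one curve with parabolic structures}, arXiv:2311.13030.

\bibitem[LM]{LM} E. Lapid and Z. Mao, \emph{A conjecture on Whittaker--Fourier coefficients of cusp forms}, J. Number Theory \textbf{146} (2015).

\bibitem[MV]{MV} E. Mukhin and A. Varchenko, \emph{Norm of a Bethe vector and the Hessian of the master function}, Compositio Math. \textbf{141} (2005).

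\bibitem[P]{P} A. Polishchuk, \emph{Compactness of Hecke operators for $PGL_2$-bundles over local fields}, arXiv:2612.36478.

\bibitem[T]{T} J. Teschner, \emph{Quantisation conditions of the quantum Hitchin system and the real geometric Langlands correspondence}, arXiv:1707.07873.

\end{thebibliography}
\end{document}
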